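\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Eb}{\mathbf{E}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}

\title[A sharp Koml\'os principle and the Kahn--Saks conjecture]
{A sharp Koml\'os principle and a rate \\ in the Kahn--Saks conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the order of growth in Koml\'os's pigeonhole principle. Among more than
$(e^2m)^{2/\ve}$ arbitrarily dependent random variables with values in $\{1,\ldots,m\}$,
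there are two with $|\Pb[Y<Y']-\Pb[Y'<Y]|<\ve$, and the exponent is optimal up to a
constant factor. We deduce that every poset of width $w$ has two elements which appear in
either order in a random linear extension with probability
$\frac12+O(\log\log w/\log w)$. This is an effective form of the \emph{Kahn--Saks conjecture},
and we also show where in the poset such a pair lies. The proofs are based on positive
definite kernels and chaining in order polytopes.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The subject of this paper is how evenly a single comparison can split the linear extensions
of a poset. This question led Brightwell, Felsner and Trotter~\cite{BFT} to the
cross--product conjecture, and it motivates the inequalities of Chan, Pak and
Panova~\cite{CPP2}. Here we treat posets of large width. We prove a sharp form of the
pigeonhole principle behind this case, and use it to show that the best split tends to an
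even one at an explicit rate.

\smallskip

For two real random variables on a common probability space, define their \emph{bias}
\[
\beta(Y,Y') \, := \, \big|\Pb[Y<Y']-\Pb[Y'<Y]\big| \, = \, \big|\Eb\sgn(Y-Y')\big|.
\]
Throughout, $P=(X,\prec)$ is a poset on $n$ elements, $e(P)$ is the number of its linear
extensions, and $L:X\to[n]$ is a linear extension chosen uniformly at random. We write
$\beta(x,y):=\beta(L(x),L(y))$. The \emph{sorting probability} $\beta(P)$ is the minimum
of $\beta(x,y)$ over distinct $x,y\in X$, see~\cite{CPP1}. The \emph{width} of $P$ is the
largest size of an antichain.

In this notation, the $\frac13$--$\frac23$ conjecture says that $\beta(P)\le\frac13$
unless $P$ is a chain. Computer-assisted proofs have now been announced, see~\cite{Agu}
and the references there. Its asymptotic companion dates from 1984.

\begin{conj}[{Kahn--Saks conjecture \cite{KS}}]\label{conj:KS}
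We have $\beta(P)\to0$ as the width of $P$ tends to infinity.
\end{conj}

Aires~\cite{Air} recently proved the conjecture, building on his work with
Kahn~\cite{AK1}. That theorem is qualitative, and we know of no published rate of
convergence. One of its ingredients is a descendant of the \emph{strange pigeonhole
principle} of Koml\'os~\cite{Kom}, which we now recall.

Let $K(m,\ve)$ be the largest $k$ for which there are random variables $Y_1,\ldots,Y_k$
with values in $[m]$, such that $\beta(Y_a,Y_b)\ge\ve$ for all $a\ne b$. No independence is
assumed, so it does not help to find two variables with the same law. Koml\'os used Ramsey
theory to show that $K(m,\ve)$ is finite. Our first result gives its order of growth in
both parameters.

\begin{thm}[Sharp Koml\'os principle]\label{t:komlos}
Let $m\ge2$ and $0<\ve\le1$. For every integer $1\le r\le1/\ve$, we have:
\begin{equation}\label{eq:komlos}
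\Big(\Big\lfloor\frac{(1-r\ve)\,m}{2}\Big\rfloor+1\Big)^{r}
\ \le \ K(m,\ve) \ \le \ \big(e^2m\big)^{2/\ve}.
\end{equation}
In particular, $m^{1/(18\ve)}\le K(m,\ve)\le m^{6/\ve}$ for all $m\ge3$ and $\ve\le\frac13$.
\end{thm}

For posets, this leads to the following bound.

\begin{thm}[Effective Kahn--Saks theorem]\label{t:width}
There is an absolute constant $C$, such that every finite poset $P$ of width $w\ge3$
satisfies
\begin{equation}\label{eq:width}
\beta(P) \ \le \ \frac{50\,\ln(C\ln w)}{\ln w}\,.
\end{equation}
\end{thm}

For example, all posets of height at most $n^{0.99}$ have
$\beta(P)=O(\log\log n/\log n)$. The proof does not rely on~\cite{Air}, so it is also a
new and short proof of Conjecture~\ref{conj:KS}. It needs neither correlation
inequalities nor mixed volumes.

\smallskip

We derive Theorem~\ref{t:width} from a local statement. Let $\widehat P$ be the poset on
$\widehat X:=X\cup\{\hat0,\hat1\}$ obtained by adding a new minimum and a new maximum, and
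put $L(\hat0):=0$, $L(\hat1):=n+1$. For $x\in X$, the set
\[
I(x) \, := \, \big\{y\in\widehat X \, : \, \Pb[L(y)\le L(x)]>\tfrac12\big\}
\]
is a lower order ideal which contains $\hat0$ and $x$, but not $\hat1$. The
\emph{median cut} of $x$ is the set of pairs $(y,z)$ such that $z$ covers $y$ in
$\widehat P$, with $y\in I(x)$ and $z\notin I(x)$. Let $\partial(x)$ be the set of elements
of $X$ which occur in these pairs. No upper cover of $x$ lies in $I(x)$, so
$x\in\partial(x)$.

\begin{thm}[Local theorem]\label{t:local}
There is an absolute constant $C$ with the following property. Let $x\in X$ and
$0<\ve\le1$. Suppose that $\beta(u,v)\ge\ve$ for all distinct $u,v\in\partial(x)$. Then:
\begin{equation}\label{eq:local}
\frac{e(P)}{e(P-x)} \ \le \ \Big(\frac{C}{\ve}\Big)^{50/\ve}.
\end{equation}
\end{thm}

The left side of \eqref{eq:local} is the average number of places at which $x$ can be
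inserted into a linear extension of $P-x$. So every element with many such places has a
nearly balanced pair on its own median cut.

While Theorem~\ref{t:komlos} is optimal up to the constant in the exponent, we do not
claim this for Theorem~\ref{t:width}. We prove no lower bound for posets,
see~$\S$\ref{ss:finrem-rate}.

\subsection*{Paper structure}
Section~\ref{s:kernels} contains the proof of the upper bound in Theorem~\ref{t:komlos}.
In Section~\ref{s:convex} we turn it into packing and oscillation bounds for affine
functions on a convex body. These are applied to order polytopes in
Section~\ref{s:poset}, where Theorems~\ref{t:local} and~\ref{t:width} are proved. The lower
bound in Theorem~\ref{t:komlos} is among the examples in Section~\ref{s:examples}, and
Section~\ref{s:finrem} has final remarks.

\section{Positive definite kernels}\label{s:kernels}

\subsection{Matrices with large imaginary parts}
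The following lemma replaces Ramsey theory. It bounds the size of a matrix without any
information on the pattern of signs.

\begin{lemma}\label{l:kernel}
Let $H$ be a positive semidefinite Hermitian $k\times k$ matrix. Suppose that
$H_{aa}\le\Gamma$ for all $a$, and that $|\operatorname{Im}H_{ab}|\ge\ve>0$ for all
$a\ne b$. Then $k\le e^{\pi\Gamma/\ve}$.
\end{lemma}

\begin{proof}
Write $H=A+\ii B$ with $A$ and $B$ real, and let $\lambda:=\pi/\ve$. For $0\le u\le1$,
the matrix
\[
A+\ii uB \ = \ \tfrac{1+u}{2}\,H \, + \, \tfrac{1-u}{2}\,\overline H
\]
is positive semidefinite. By the Schur product theorem, so are all its entrywise powers.
Hence the entries of each power have a nonnegative sum. Expanding the exponential, whose
constant term contributes $k^2$, we get:
\begin{equation}\label{eq:schur}
\sum_{a,b}e^{\lambda A_{ab}}\cos(\lambda uB_{ab})
\ = \ \operatorname{Re}\sum_{a,b}e^{\lambda(A_{ab}+\ii uB_{ab})} \ \ge \ k^2.
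\end{equation}
We average this inequality against the probability density $\frac\pi2\sin(\pi u)$ on
$[0,1]$. Let
\[
\Lambda(t) \ := \ \frac\pi2\int_0^1\sin(\pi u)\cos(tu)\,du
\ = \ \frac{\pi^2(1+\cos t)}{2\,(\pi^2-t^2)}\,,
\]
where $\Lambda(\pm\pi)=0$. Then $\Lambda(0)=1$, and $\Lambda(t)\le0$ for all $|t|\ge\pi$.
Since $B_{aa}=0$ and $|\lambda B_{ab}|\ge\pi$ for $a\ne b$, we obtain:
\[
k^2 \ \le \ \sum_{a,b}e^{\lambda A_{ab}}\Lambda(\lambda B_{ab})
\ \le \ \sum_a e^{\lambda A_{aa}} \ \le \ k\,e^{\lambda\Gamma}. \qedhere
\]
\end{proof}

\subsection{From biases to matrices}
Let $J$ be the set of odd integers in $[m-1]$, and put
$c_j:=\frac2m\cot\frac{\pi j}{2m}>0$ for $j\in J$.

\begin{lemma}\label{l:sign}
For all integers $d$ with $|d|<m$, we have
$\sgn(d)=\sum_{j\in J}c_j\sin(\pi jd/m)$. Moreover,
$\sum_{j\in J}c_j\le\frac2\pi(\ln m+2)$.
\end{lemma}

\begin{proof}
Both sides of the identity are odd in $d$, so we can assume that $1\le d<m$. The vectors
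$\big(\sin\frac{\pi jd}{m}\big)_{1\le d<m}$, for $1\le j<m$, form an orthogonal basis of
$\rr^{m-1}$, and each has squared norm $m/2$. The coordinates of the $j$-th vector sum to
$\cot\frac{\pi j}{2m}$ for odd $j$, and to zero for even $j$. So the identity is the
expansion of the all-ones vector in this basis. For the second part, use
$c_j\le\frac4{\pi j}$ and $\sum_{j\in J}\frac1j\le1+\frac12\ln m$.
\end{proof}

\begin{proof}[Proof of the upper bound in \eqref{eq:komlos}]
Let $Y_1,\ldots,Y_k$ take values in $[m]$ and have pairwise biases at least $\ve$. Define
\[
H_{ab} \ := \ \sum_{j\in J}c_j\,\Eb\,e^{\ii\pi j(Y_a-Y_b)/m}.
\]
This is a positive combination of Gram matrices, so it is positive semidefinite. By
Lemma~\ref{l:sign}, we have $\operatorname{Im}H_{ab}=\Eb\sgn(Y_a-Y_b)$ and
$H_{aa}\le\frac2\pi(\ln m+2)$. Now Lemma~\ref{l:kernel} gives $k\le(e^2m)^{2/\ve}$.
\end{proof}

\section{Biased families on convex bodies}\label{s:convex}

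\subsection{Definitions and tools}
Let $Q\subset\rr^n$ be a convex body with the uniform probability measure. We view
functions on $Q$ as random variables. By the Brunn--Minkowski inequality, an affine
function is either constant or has a log-concave density. We use two standard estimates,
in which $Z$ need not be centered.

\begin{thm}[{Lata{\l}a \cite{Lat}, Borell \cite{Bor}; see also \cite[$\S$2.4]{BGVV}}]
There is an absolute constant $\kappa\ge2$, such that for every real random variable $Z$
with a log-concave density, we have:
\begin{align}
\Pb\big[\,|Z|\le t\,\big] \ &\le \ \kappa\,t/\Eb|Z| \qquad\text{for all }t>0,\label{eq:small}\\
\Eb\exp\Big(\frac{|Z|}{\kappa\,\Eb|Z|}\Big) \ &\le \ 2.\label{eq:tail}
\end{align}
\end{thm}

Both inequalities clearly hold also when $Z$ is a nonzero constant. We need one more
estimate, for functions which are only concave.

\begin{lemma}\label{l:concave}
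Let $G\ge0$ be a continuous concave function on $Q$. Suppose that
$\Pb[G\ge T]\ge\frac12$ for some $T>0$. Then $\Pb[G<1]\le1/T$.
\end{lemma}

\begin{proof}
We can assume that $T>1$. By concavity, the set $\{G\ge1\}$ contains
$(1-\frac1T)\,Q+\frac1T\,\{G\ge T\}$. The multiplicative form of the Brunn--Minkowski
inequality gives $\Pb[G\ge1]\ge2^{-1/T}\ge1-1/T$.
\end{proof}

Fix a finite family $(F_v)_{v\in V}$ of distinct affine functions on $Q$, and fix
$0<\ve\le1$. All distances and diameters in $V$ refer to the metric
\[
\rho(u,v) \ := \ \Eb\,|F_u-F_v|.
\]
A subset $S\subseteq V$ is \emph{$\ve$-biased} if $\beta(F_u,F_v)\ge\ve$ for all distinct
$u,v\in S$. It is \emph{$s$-separated} if $\rho(u,v)\ge s$ for all distinct $u,v\in S$.

\subsection{Packing bound}
Theorem~\ref{t:komlos} implies that a biased set has bounded dimension as a metric space.

\begin{lemma}\label{l:packing}
Let $s>0$ and $R\ge1$. Suppose that $S\subseteq V$ is $\ve$-biased, $s$-separated, and has
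diameter at most $Rs$. Then:
\[
|S| \ \le \ N(R) \ := \ \big(500\,\kappa R/\ve^2\big)^{4/\ve}.
\]
\end{lemma}

\begin{proof}
Fix $o\in S$, and let $\tau:=\ve s/(4\kappa)$ and $T:=8Rs/\ve$. For $u\in S$, let $Z_u$ be
the point of $[-T,T]$ nearest to $F_u-F_o$, and let $Y_u:=\lfloor Z_u/\tau\rfloor$. All
$Y_u$ take values in one interval of $m$ integers, where
$m\le2T/\tau+2\le66\,\kappa R/\ve^2$.

Let $u,v\in S$ be distinct. Truncation and rounding are monotone, so $\sgn(Y_u-Y_v)$ is
either $\sgn(F_u-F_v)$ or zero. The two signs agree unless
\[
|F_u-F_o|>T,\qquad |F_v-F_o|>T,\qquad\text{or}\qquad |F_u-F_v|\le\tau.
\]
By Markov's inequality, each of the first two events has probability at most $\ve/8$. By
\eqref{eq:small}, the third has probability at most $\kappa\tau/s=\ve/4$. Therefore
$\beta(Y_u,Y_v)\ge\ve/2$, and \eqref{eq:komlos} gives $|S|\le(e^2m)^{4/\ve}\le N(R)$.
\end{proof}

\subsection{Oscillation bound}
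For a nonempty $S\subseteq V$, let $\osc(S):=\max_{u,v\in S}|F_u-F_v|$. The next bound
does not depend on the size of $S$.

\begin{lemma}\label{l:chaining}
There is an absolute constant $C_1\ge1$, such that every nonempty $\ve$-biased set $S$ of
diameter at most $\Delta$ satisfies $\Eb\osc(S)\le C_1\Delta/\ve^2$.
\end{lemma}

\begin{proof}
We can assume that $\Delta>0$. Fix $o\in S$ and let $S_0:=\{o\}$. For $j\ge1$, let $S_j$
be a maximal $2^{-j}\Delta$-separated subset of $S$. Then $S_j=S$ for large $j$, and
$|S_j|\le N(2^j)$ by Lemma~\ref{l:packing}. For each $u\in S_j$, choose
$p_j(u)\in S_{j-1}$ at distance at most $2^{1-j}\Delta$ from $u$. Put
\[
M_j \ := \ \max_{u\in S_j}\big|F_u-F_{p_j(u)}\big|
\qquad\text{and}\qquad \theta_j \ := \ 2^{1-j}\kappa\Delta.
\]
Following the maps $p_j$ down to $o$ shows that $\osc(S)\le2\sum_{j\ge1}M_j$. By Jensen's
inequality and \eqref{eq:tail}, we have:
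\[
\exp\big(\Eb M_j/\theta_j\big) \ \le \
\sum_{u\in S_j}\Eb\exp\big(|F_u-F_{p_j(u)}|/\theta_j\big) \ \le \ 2N(2^j).
\]
Since $\ln\big(2N(2^j)\big)=O(j/\ve^2)$, this gives $\Eb M_j=O(j\,2^{-j}\Delta/\ve^2)$
with an absolute implied constant. Summing over $j$ proves the lemma.
\end{proof}

\section{Balanced pairs via order polytopes}\label{s:poset}

\subsection{Setup}
Theorem~\ref{t:local} is trivial for $n=1$, so let $n\ge2$. Denote by $\cO(P)$ the
\emph{order polytope}, which consists of all weakly order-preserving maps $X\to[0,1]$.
Linear extensions cut it into $e(P)$ simplices of volume $1/n!$ each, see~\cite{Sta}.

We apply Section~\ref{s:convex} to the dilation $Q:=n\,\cO(P)$ and to $V:=\widehat X$.
Here $F_v$ is the coordinate function for $v\in X$, while $F_{\hat0}:=0$ and
$F_{\hat1}:=n$. The polytope $Q$ is defined by the inequalities $F_y\le F_z$, one for each
cover relation of $\widehat P$. The relative order of the coordinates is a uniform linear
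extension, so $\beta(F_u,F_v)=\beta(u,v)$. A pair which contains $\hat0$ or $\hat1$ has
bias~$1$.

\subsection{Elements with large windows}
Write $W(x):=e(P)/e(P-x)$. The two lemmas in this subsection are essentially known
(see~$\S$\ref{ss:finrem-poset}), and their proofs are short.

\begin{lemma}[{\cite{EHS}}]\label{l:EHS}
For every antichain $A\subseteq X$, we have $\sum_{x\in A}e(P-x)\le e(P)$. In particular,
a poset of width $w$ has an element $x$ with $W(x)\ge w$.
\end{lemma}

\begin{proof}
The \emph{chain polytope} of $P$ consists of all nonnegative vectors in $\rr^X$ whose sum
along every chain is at most~$1$. Its volume is $e(P)/n!$ by~\cite{Sta}, and it contains
the indicator vector $\mathbf 1_A$. The facet on which the $x$-coordinate vanishes is the
chain polytope of $P-x$. For $x\in A$, the pyramid over this facet with apex
$\mathbf 1_A$ has volume $e(P-x)/n!$. These pyramids lie in the chain polytope and have
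disjoint interiors.
\end{proof}

\begin{lemma}\label{l:window}
For all $x\in X$ and $v\in\widehat X-x$, we have $\rho(x,v)\ge W(x)/4$.
\end{lemma}

\begin{proof}
Forgetting the $x$-coordinate maps $Q$ into $n\,\cO(P-x)$. The volumes of these two
polytopes are $e(P)\,n^n/n!$ and $e(P-x)\,n^{n-1}/(n-1)!$, and their ratio is $W(x)$. In
each fiber, the condition $|F_x-F_v|\le t$ defines an interval of length at most $2t$. So
$\Pb[\,|F_x-F_v|\le t\,]\le2t/W(x)$, and
\[
\rho(x,v) \ \ge \ \int_0^{W(x)/2}\Big(1-\frac{2t}{W(x)}\Big)\,dt \ = \ \frac{W(x)}4\,.\qedhere
\]
\end{proof}

\subsection{The median cut}
Fix $x\in X$, and let $\cC$ be its median cut. For $(y,z)\in\cC$, we call the nonnegative
random variable $F_z-F_y$ the \emph{slack} of the pair, and its mean $\rho(y,z)$ the
\emph{length}. The next two lemmas pull in opposite directions: some slack is usually
small, while all lengths are large.

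\begin{lemma}\label{l:cut}
Let $M:=\min_{(y,z)\in\cC}(F_z-F_y)$. Then $\Pb[M<1]>\frac12$.
\end{lemma}

\begin{proof}
Subtract $1$ from $F_v$ for every $v\notin I(x)$, including $v=\hat1$. Since $I(x)$ is a
lower ideal, this decreases $F_z-F_y$ by $1$ for the pairs in $\cC$, and preserves it for
all other cover relations of $\widehat P$. Hence the subset $\{M\ge1\}$ of $Q$ is a
translate of $(n-1)\,\cO(P)$. Its probability is $(1-\frac1n)^n<\frac12$.
\end{proof}

\begin{lemma}\label{l:long}
Suppose that $\partial(x)$ is $\ve$-biased. Let $(y,z)\in\cC$ have length $\ell$. Then:
\[
\ell \ \ge \ \frac{\ve^2\,W(x)}{16\,\kappa}
\qquad\text{and}\qquad
\max\big\{\rho(x,y),\,\rho(x,z)\big\} \ \le \ \frac{5\kappa\ell}{\ve^2}\,.
\]
\end{lemma}

\begin{proof}
It suffices to prove that
\begin{equation}\label{eq:near}
\rho(x,z) \ \le \ 4\kappa\ell/\ve^2.
\end{equation}
Indeed, $z\ne x$, so the first inequality then follows from Lemma~\ref{l:window}. The
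second follows from the triangle inequality.

If $y=x$, then \eqref{eq:near} is trivial. Otherwise, the definition of $I(x)$ and the
bias assumption give $\Pb[F_y<F_x]\ge\frac{1+\ve}2$ and $\Pb[F_z<F_x]\le\frac{1-\ve}2$.
Thus $\Pb[F_y<F_x\le F_z]\ge\ve$. By Markov's inequality, the slack $F_z-F_y$ exceeds
$2\ell/\ve$ with probability at most $\ve/2$. Using \eqref{eq:small}, we conclude:
\[
\frac\ve2 \ \le \ \Pb\Big[\,|F_z-F_x|\le\frac{2\ell}\ve\,\Big]
\ \le \ \frac{2\kappa\ell}{\ve\,\rho(x,z)}\,.
\]
This is \eqref{eq:near}.
\end{proof}

\subsection{Proofs of the poset theorems}
A union bound over $\cC$ would not be enough, since we have no control over $|\cC|$.
Instead, we split the pairs of each dyadic length into a bounded number of classes, and
show that each class behaves like a single pair.

\begin{proof}[Proof of Theorem~\ref{t:local}]
The set $\partial(x)\cup\{\hat0,\hat1\}$ is $\ve$-biased, and hence so are all its subsets.
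Let $r_0:=\ve^2W(x)/(16\kappa)$. For $r\in\{r_0,2r_0,4r_0,\ldots\}$, let $\cC_r$ be the set
of pairs in $\cC$ with length in $[r,2r)$. By Lemma~\ref{l:long}, these sets
partition~$\cC$.

Fix $r$, and let $V_r\subseteq\widehat X$ be the set of elements occurring in the pairs
of $\cC_r$. By Lemma~\ref{l:long} again, $V_r$ has diameter at most $20\kappa r/\ve^2$.
Put
\[
\Delta \ := \ \frac{\ve^2r}{64\,\kappa\,C_1}
\qquad\text{and}\qquad
N \ := \ N\big(2560\,\kappa^2C_1/\ve^4\big),
\]
and note that $N$ does not depend on $r$. By Lemma~\ref{l:packing}, a maximal
$\frac\Delta2$-separated subset of $V_r$ has at most $N$ points. Assign each element of
$V_r$ to a nearest one of them. This partitions $V_r$ into at most $N$ \emph{clusters} of
diameter at most $\Delta$.

Let $A,B$ be clusters such that $\cC_r\cap(A\times B)$ contains some pair $(y_0,z_0)$.
Define
\[
G \ := \ \min\big\{F_z-F_y \, : \, (y,z)\in\cC_r\cap(A\times B)\big\}.
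\]
This is a nonnegative concave function on $Q$, and
\[
G \ \ge \ (F_{z_0}-F_{y_0}) \, - \, \osc(A) \, - \, \osc(B).
\]
By \eqref{eq:small}, we have $F_{z_0}-F_{y_0}\le r/(4\kappa)$ with probability at most
$\frac14$. By Lemma~\ref{l:chaining}, the mean of $\osc(A)+\osc(B)$ is at most
$r/(32\kappa)$, so this sum exceeds $r/(8\kappa)$ with probability at most $\frac14$.
Therefore $\Pb[G\ge r/(8\kappa)]\ge\frac12$, and Lemma~\ref{l:concave} gives
\[
\Pb[G<1] \ \le \ 8\kappa/r.
\]

The variable $M$ in Lemma~\ref{l:cut} is the minimum of these functions $G$ over all $r$,
$A$ and $B$. Hence
\[
\frac12 \ < \ \Pb[M<1] \ \le \ \sum_{j\ge0}N^2\,\frac{8\kappa}{2^jr_0}
\ = \ \frac{256\,\kappa^2N^2}{\ve^2\,W(x)}\,.
\]
Finally, $N=(C_2/\ve^6)^{4/\ve}$ for an absolute constant $C_2$. We conclude that
\[
W(x) \ \le \ 512\,\kappa^2\,\ve^{-2}\,\big(C_2/\ve^6\big)^{8/\ve} \ \le \ (C/\ve)^{50/\ve}
\]
for a sufficiently large absolute constant $C$.
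\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:width}]
Take $C\ge e$ as in Theorem~\ref{t:local}, and let $\ve:=\beta(P)$. If $\ve\le1/\ln w$,
then \eqref{eq:width} holds. Otherwise, apply Theorem~\ref{t:local} to the element given
by Lemma~\ref{l:EHS}. We get:
\[
\ln w \ \le \ \frac{50}\ve\,\ln\frac C\ve \ \le \ \frac{50}\ve\,\ln(C\ln w).\qedhere
\]
\end{proof}

\section{Examples}\label{s:examples}

\subsection{The lower bound in the Koml\'os principle}
Let $1\le r\le1/\ve$ and $q:=\lfloor(1-r\ve)m/2\rfloor+1$. For every word $p$ of length
less than $r$ in the alphabet $[q]$, let $U_p$ be uniform in $[m]$. Let $T$ be uniform in
$[r]$, and take all these variables independent. For a word $a\in[q]^r$, define
$Y_a\in[m]$ by
\[
Y_a \ \equiv \ a_T \, + \, U_{a_1\cdots a_{T-1}} \pmod m.
\]

\begin{prop}\label{p:lower}
We have $\beta(Y_a,Y_b)\ge\ve$ for all distinct $a,b\in[q]^r$.
\end{prop}

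\begin{proof}
Let $j$ be the first position where $a$ and $b$ differ, and suppose that
$d:=b_j-a_j>0$. If $T<j$, then $Y_a=Y_b$. Given any value $T>j$, the variables $Y_a$ and
$Y_b$ are independent and uniform. Neither case contributes to $\Eb\sgn(Y_b-Y_a)$. Given
$T=j$, the variable $Y_a$ is uniform and $Y_b\equiv Y_a+d$. Then $Y_b<Y_a$ with
probability $d/m$, and $Y_b>Y_a$ otherwise. Thus
\[
\Eb\sgn(Y_b-Y_a) \ = \ \frac1r\Big(1-\frac{2d}m\Big)
\ \ge \ \frac1r\Big(1-\frac{2(q-1)}m\Big) \ \ge \ \ve.\qedhere
\]
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{t:komlos}]
Proposition~\ref{p:lower} gives the lower bound in \eqref{eq:komlos}. Now let $m\ge3$ and
$\ve\le\frac13$, and take $r:=\lfloor\frac1{3\ve}\rfloor\ge\frac1{6\ve}$. Then
$q\ge\lfloor m/3\rfloor+1\ge m^{1/3}$, so $K(m,\ve)\ge m^{1/(18\ve)}$. The remaining
inequality follows from $e^2m\le m^3$.
\end{proof}

\subsection{Biased families on a simplex}
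One might hope that convexity makes the bound in Lemma~\ref{l:packing} polynomial in
$1/\ve$. This is false, already for bounded $R$.

\begin{prop}\label{p:simplex}
There are absolute constants $c,R>0$ with the following property. For every $r\ge1$, some
simplex carries $3^r$ linear functions whose pairwise biases are at least $c\,r^{-3/2}$,
and whose pairwise distances are within a factor $R$ of each other.
\end{prop}

\begin{proof}
Take independent exponential variables of mean one: $A_{p,i}$ for words $p$ of length less
than $r$ over $\mathbb Z_3$ and $i\in\mathbb Z_3$, and $B_{a,j},B'_{a,j}$ for
$a\in\mathbb Z_3^r$ and $j\in[r]$. Define
\[
G_a \ := \ \sum_{j=1}^r\big(A_{a_1\cdots a_{j-1},\,a_j}-A_{a_1\cdots a_{j-1},\,a_j+1}
+B_{a,j}-B'_{a,j}\big).
\]
Let $a\ne b$ first differ in position $j$. By symmetry, we can assume that $b_j=a_j+1$.
Then $G_a-G_b$ is the sum of one term of the form $A-2A'+A''$ and of $s:=4r-2j$
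differences of two exponentials, all independent. Its characteristic function $\phi$
satisfies
\[
\phi(\theta) \, = \, \frac{(1+\theta^2)^{-s}}{(1-\ii\theta)^2(1+2\ii\theta)}\,,
\qquad
\operatorname{Im}\phi(\theta) \, = \, \frac{2\theta^3}{(1+\theta^2)^{s+2}(1+4\theta^2)}\,.
\]
By Fourier inversion,
$\Eb\sgn(G_a-G_b)=\frac2\pi\int_0^\infty\operatorname{Im}\phi(\theta)\,\frac{d\theta}\theta$.
The integrand is positive, and the range $\theta\le r^{-1/2}$ contributes at least
$c\,r^{-3/2}$. Next, $G_a-G_b$ is log-concave, with mean zero and variance $2s+6$, where
$2r\le s\le4r$. So $\Eb|G_a-G_b|=\Theta(\sqrt r)$ by \eqref{eq:tail}.

Finally, add one more exponential variable, and divide all the variables by their sum.
This gives a uniform point of a simplex, independent of the sum. The biases do not change,
and all distances are multiplied by the same factor.
\end{proof}

\section{Final remarks}\label{s:finrem}

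\subsection{}\label{ss:finrem-rate}
We do not determine the largest sorting probability among posets of width $w$.
Proposition~\ref{p:simplex} shows that no bound in Lemma~\ref{l:packing} can be smaller
than $\exp(c\,\ve^{-2/3})$. So an improvement of that lemma alone cannot take
\eqref{eq:width} below the order $(\log w)^{-3/2}$. The functions in the proposition are
not given as coordinates of an order polytope, and we do not know whether posets can
imitate them. Note also that \eqref{eq:width} has content only for very large~$w$.

\subsection{}
The idea of attacking Conjecture~\ref{conj:KS} by a pigeonhole principle for dependent
variables is due to Koml\'os~\cite{Kom}, and was developed in \cite{AK1,Air}. The use of
the Brunn--Minkowski inequality for balanced pairs goes back to Kahn and Linial~\cite{KL},
see also Friedman~\cite{Fri}. For a different route to the bound $1/e-o(1)$ on the balance
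of wide posets, see~\cite{ACPP}. The paper~\cite{Air} also contains a structural theorem
on configurations of many elements, which we do not recover.

\subsection{}\label{ss:finrem-poset}
Lemma~\ref{l:window} is a variant of the window estimates of Aires and Kahn~\cite{AK1}.
Lemma~\ref{l:cut} holds for every order ideal. It is a geometric counterpart of the unit
flow through the Hasse diagram which underlies the recurrences of Edelman, Hibi and
Stanley~\cite{EHS} and of Sidorenko~\cite{Sid}. The proof of Lemma~\ref{l:chaining} is the
standard chaining argument, cf.~\cite{Dud}.

\subsection{}
Lemma~\ref{l:kernel} is an instance of the linear programming method of Delsarte,
see~\cite{DGS}. The function $\Lambda$ is Logan's extremal positive definite function
which is eventually nonpositive~\cite{Log}. The logarithm in Lemma~\ref{l:sign} is the
familiar one from triangular truncation of matrices~\cite{KP}. What makes the method work
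here is that in \eqref{eq:schur} the phase can be varied while the real weights
$e^{\lambda A_{ab}}$ stay fixed.

\subsection{}
Lemma~\ref{l:kernel} also applies to tournaments. Suppose that the signs of the numbers
$T_{ab}=\langle p_a,q_b\rangle$, $a\ne b$, define a tournament on $k$ vertices. Suppose
also that $|T_{ab}|\ge1$ for $a\ne b$, and that the real vectors $p_a,q_a$ have squared
norms at most $\gamma$. The Gram matrix of the vectors $(p_a+\ii q_a)/\sqrt2$ then
satisfies the assumptions of the lemma with $\Gamma=\gamma$ and $\ve=1$, so
$\gamma\ge\frac1\pi\ln k$. By Lemma~\ref{l:sign}, the transitive tournament has such a
representation with $\gamma\le\frac2\pi(\ln k+2)$. Thus it has the smallest margin
complexity among all tournaments, up to a factor $2+o(1)$.

\end{document}
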